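\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Pin}{\operatorname{Pin}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\wM}{\widetilde M}

\begin{document}

\title{On exotic four-manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

One may ask of any curvature condition whether it singles out a smooth
structure on a given topological manifold. In high dimensions positive
Ricci curvature does not. For example, Wraith \cite{Wraith} found such
metrics on all exotic spheres that bound parallelizable manifolds, and
they also exist on exotic copies of $\R P^5$ \cite{Dessai-GA}. Below
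dimension four the smooth structure is unique. In dimension four,
Sha and Yang \cite{Sha-Yang} and Perelman \cite{Perelman} constructed
Ricci-positive metrics on connected sums of copies of $S^2\times S^2$
and $\pm\C P^2$. Torus-invariant metrics were obtained in \cite{BM07},
and Einstein metrics on the sums of $S^2\times S^2$ have appeared
recently \cite{Broder-Lafuente, Chu-Stern}. These results concern
standard smooth structures. To our knowledge, no two Ricci-positive
closed four-manifolds have been known to be homeomorphic without being
diffeomorphic.

The same dimension has been left open in the study of the moduli space
of Ricci-positive metrics modulo diffeomorphisms. This space is
connected in dimension three, by Hamilton's theorem \cite{Hamilton} and
the rigidity of spherical space forms. The lowest dimension in which we
know of disconnected examples is five \cite{Dessai-GA, Goodman}. This
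article settles both existence questions.

\vskip0.2cm

{\bf Theorem}. {\it {\rm (1)} For every $n\geq5$ there are two closed
four-manifolds with Euler characteristic $n$ and positive Ricci
curvature that are homeomorphic but not diffeomorphic. For every
$k\geq3$ the manifold $\R P^4\,\#\,k(S^2\times S^2)$ belongs to such a
pair.

{\rm (2)} Let $N$ be a closed smooth non-orientable four-manifold with
$\pi_1(N)=\Z_2$ and $w_2(N)=0$, and let $\ell\geq1$. For all
sufficiently large $k$, the moduli space of Ricci-positive metrics on
$N\,\#\,k(S^2\times S^2)$ has at least $\ell$ connected components.}

\vskip0.2cm

The construction adapts a method of Bazaikin and Matvienko \cite{BM10}.
They resolve an isolated singular point by inserting a small Ricci-flat
model. The model suggests a form of the metric in which the Ricci tensor
is controlled by a linear expression in one function, and a monotone
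choice of this expression joins the model to the surrounding positively
curved space. The result is then lifted to a torus bundle by
\cite{GPT}. We perform the two steps at once, for a circle bundle that
degenerates at finitely many points. The model is the Taub--NUT metric
in the form of Gibbons and Hawking \cite{GH}, and we insert it with both
orientations. Reversing the orientation at a single point can change
the smooth structure of the total space and keep its topology.
Ricci-flat models were glued into Ricci-positive spaces already by
Anderson \cite{Anderson}. Taub--NUT spaces, all with one orientation,
occur as bubbles in Foscolo's collapsing metrics \cite{Foscolo}.

The topological tools are due to Kreck \cite{Kreck84, Kreck99}, Stolz
\cite{Stolz}, Kirby and Taylor \cite{KT}, and Hambleton, Kreck and
Teichner \cite{HKT}. Our manifolds are sums of copies of $\R P^4$ along
circles, as in \cite{HKT}. Positive {\it scalar} curvature on such sums
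comes from the surgery construction of \cite{GL}, which has no general
analogue for Ricci curvature. Ruberman \cite{Ruberman} used an eta
invariant to show that the moduli space of metrics of positive scalar
curvature on a non-orientable four-manifold can be disconnected. The
proof of part (2) uses a fixed-point version of that idea.

We end the introduction with two questions that the theorem leaves open.

\vskip0.2cm

{\bf Question 1}. {\it Is there an exotic pair of closed orientable
four-manifolds with positive Ricci curvature?}

\vskip0.2cm

All our examples are non-orientable, and the method needs this. The
invariant we use survives connected sum with $S^2\times S^2$, whereas
homeomorphic orientable four-manifolds become diffeomorphic after enough
such sums \cite{Gompf}.

\vskip0.2cm

{\bf Question 2}. {\it Does an exotic $\R P^4$ admit positive Ricci
curvature?}

\vskip0.2cm

Part (2) applies to the exotic projective spaces of Cappell and Shaneson
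\cite{CS}, so they admit such metrics after stabilization.

\section{Circle manifolds over a hemisphere}

Let $\gamma$ be the unit round metric on $S^3$, let $\sigma$ be the
reflection in the equator, and let $B$ be the closed upper hemisphere.
Choose $n\geq1$ points $p_1,\ldots,p_n$ inside $B$ and signs
$s_1,\ldots,s_n\in\{\pm1\}$. Put $s=\sum s_i$. The pairs $(n,s)$ that
arise are those with $|s|\leq n$ and $s\equiv n \pmod 2$.

A principal circle bundle over $B\setminus\{p_1,\ldots,p_n\}$ is
determined by its Euler numbers on small spheres around the $p_i$, and
these numbers are arbitrary. Take the bundle with Euler numbers $s_i$.
Let $r$ denote the distance to $p_i$. Over a small punctured ball around
$p_i$ we identify the bundle with the product of an interval and the
Hopf fibration $S^3\to S^2$, composed with a reflection of $S^2$ if the
sign requires it. Using $\sqrt r$ as a radial coordinate, we regard this
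product as a punctured ball in $\C^2$ and add the origin $q_i$.

The result is a compact smooth four-manifold $W=W(n,s)$ with a circle
action. The action is free outside the fixed points $q_1,\ldots,q_n$,
and $W/S^1=B$. Up to equivariant diffeomorphism $W$ depends only on
$(n,s)$. Indeed, the points can be moved by a diffeomorphism of $B$, and
any two isomorphisms between circle bundles over $S^2$ are isotopic. The
local models for $s_i=1$ and $s_i=-1$ differ by a reflection of the
base. Hence we can orient $W$ so that the circle acts on $T_{q_i}W$ with
weights $(1,s_i)$ in a positive frame.

Let $\wM(n,s)$ be the double of $W$. It carries a circle action with
orbit space $S^3$ and $2n$ fixed points. The reflection $\rho$ that
exchanges the two halves commutes with this action and covers $\sigma$.
Write $-x$ for the image of $x$ under $-1\in S^1$, and put
$$
\iota(x)=\rho(-x).
$$
A fixed point of $\iota$ would lie over the equator, where $\rho$ is the
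identity and the circle acts freely. So $\iota$ is a free
orientation-reversing involution, and we define
$$
M(n,s)=\wM(n,s)/\iota .
$$
In other words, $M(n,s)$ is obtained from $W$ by identifying $x$ with
$-x$ on $\partial W$.

{\bf Example 0}. The manifold $W(1,1)$ is the four-disk with the Hopf
action. Thus $\wM(1,1)=S^4$ and $M(1,1)=\R P^4$.

{\bf Example 1}. Let the circle rotate both factors of $S^2\times D^2$.
The orbit space is a three-disk, and the two fixed points have weights
$(1,1)$ and $(1,-1)$. Thus $W(2,0)=S^2\times D^2$.

{\bf Example 2}. Join the points $p_i$ by an arc. Its preimage in
$W(n,n)$ is a chain of two-spheres, and contracting the chain leaves the
cone over a lens space $S^3/\Z_n$. So $M(n,n)$ resolves an orbifold with
one singular point $\C^2/\Z_n$. For $n=2$ this is the blow-up considered
in \cite{BM10}.

\vskip0.2cm

{\bf Lemma 1}. {\it The manifolds $W(n,s)$ and $\wM(n,s)$ are simply
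connected and spin. The manifold $M(n,s)$ is non-orientable, with
fundamental group $\Z_2$ and Euler characteristic $n$.}

\vskip0.2cm

{\bf Proof}. Remove the fixed points from $W$ or from $\wM$. This
changes neither $\pi_1$ nor $H^2$. What remains is a circle bundle over
a simply connected open subset of $B$ or $S^3$. Its fundamental group is
generated by an orbit, and an orbit near $q_1$ is contractible. Its
tangent bundle is trivial, since $TS^3$ and the vertical line bundle are
trivial. Finally, $\chi(\wM)$ equals the number of fixed points, which
is $2n$. The lemma follows.

\vskip0.2cm

{\bf Lemma 2}. {\it There are diffeomorphisms
$$
M(n+2,s)\cong M(n,s)\,\#\,(S^2\times S^2),\qquad
\wM(n,s)\cong S^4\,\#\,(n-1)(S^2\times S^2).
$$}

{\bf Proof}. The configuration that defines $M(n+2,s)$ contains two
points of opposite signs. Enclose them in a three-disk $D$ inside $B$
that contains no other $p_i$. The bundle over $\partial D$ is trivial,
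and by Example 1 the preimage of $D$ is $S^2\times D^2$. Replacing this
preimage by $D\times S^1$ gives $M(n,s)$. Hence $M(n+2,s)$ is obtained
from $M(n,s)$ by surgery on a free orbit. The orbit is contractible, so
the surgery amounts to connected sum with an $S^2$-bundle over $S^2$.
This bundle is trivial, because the universal cover of $M(n+2,s)$ is
spin.

The configuration in $S^3$ that defines $\wM(n,s)$ has $n$ points of
each sign. The same argument removes $n-1$ pairs and ends with $S^4$.
This proves the lemma.

\vskip0.2cm

{\bf Theorem 1}. {\it Each $M(n,s)$ admits a metric $g(n,s)$ of positive
Ricci curvature, and the following statements hold.

{\rm (a)} $M(n,s)$ and $M(n,s')$ are homeomorphic if and only if
$s\equiv\pm s'\pmod 8$.

{\rm (b)} If $M(n,s)$ and $M(n,s')$ are diffeomorphic, then
$s\equiv\pm s'\pmod{16}$.

{\rm (c)} Let $\Phi:M(n,s)\to M(n,s')$ be a diffeomorphism. If $g(n,s)$
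and $\Phi^*g(n,s')$ are joined by a path of metrics of positive scalar
curvature, then $|s|=|s'|$.}

\vskip0.2cm

The smallest exotic pair in this family consists of $M(5,5)$ and
$M(5,3)$, whose configurations differ in one sign. We construct the
metrics in Section 3. In Section 4 we prove (a)--(c) and deduce the
theorem of the introduction.

\section{Lifting positive Ricci curvature over the singular points}

In this section we prove the following statement.

\vskip0.2cm

{\bf Theorem 2}. {\it The manifold $\wM(n,s)$ admits a metric of
positive Ricci curvature that is invariant under the circle action and
under $\rho$.}

\vskip0.2cm

Such a metric is invariant under $\iota$, and $g(n,s)$ will be its
quotient. Away from the fixed points we consider metrics
$$
g=V\gamma+\frac{\eps^2}{V}\,\theta^2. \eqno{(1)}
$$
Here $\eps>0$ is a constant, $V$ is a positive function on the base, and
$\theta$ is a connection form with integral $2\pi$ over an orbit. Define
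a one-form $\omega$ and a function $T$ on the base by
$$
\eps\,d\theta=*\omega,\qquad
T=\frac{\Delta V}{V}+\frac{|\omega|^2-|dV|^2}{V^2}.
$$
The norms, the Hodge star and $\Delta=\operatorname{tr}\Hess$ refer to
$\gamma$.

\vskip0.2cm

{\bf Lemma 3}. {\it Let $X_0$ be a unit vertical vector for the metric
{\rm (1)}, and let $X$ be a vector in the base, identified with its
horizontal lift. Then
$$
\begin{array}{rcl}
\Ric(X_0,X_0)&=&\dfrac{T}{2V},\\[2mm]
\Ric(X_0,X)&=&\pm\dfrac{\sqrt V}{2}\,\bigl(*d(V^{-2}\omega)\bigr)(X),\\[2mm]
\Ric(X,X)&=&2|X|^2+\dfrac{\omega(X)^2-dV(X)^2}{2V^2}-\dfrac T2\,|X|^2 .
\end{array}\eqno{(2)}
$$}

{\bf Proof}. Put $V=e^{2u}$, $\hat\gamma=e^{2u}\gamma$,
$\varphi=e^{-u}$ and $F=\eps\,d\theta$. Then
$g=\hat\gamma+\varphi^2(\eps\theta)^2$. With hats denoting operations
of $\hat\gamma$, the standard formulas for a Riemannian submersion
\cite[Chapter 9]{Besse} give
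$$
\begin{array}{rcl}
\Ric(X_0,X_0)&=&-\varphi^{-1}\hat\Delta\varphi
 +\frac14\varphi^2\,\hat\gamma^{ik}\hat\gamma^{jl}F_{ij}F_{kl},\\[1mm]
\Ric(X_0,X)&=&\pm\frac12\varphi^{-2}
 \bigl(\hat*\,d(\varphi^3\,\hat*F)\bigr)(X),\\[1mm]
\Ric(X,X)&=&\widehat{\Ric}(X,X)-\varphi^{-1}\widehat{\Hess}\,\varphi(X,X)
 -\frac12\varphi^2|i_XF|_{\hat\gamma}^2 .
\end{array}
$$
Since the base has dimension three and $\Ric_\gamma=2\gamma$, we have
$$
\widehat{\Ric}=2\gamma-\Hess u+du^2-(\Delta u+|du|^2)\gamma,
$$
$$
\varphi^{-1}\widehat{\Hess}\,\varphi=-\Hess u+3\,du^2-|du|^2\gamma .
$$
Moreover, $\hat*=V^{-1/2}*$ on two-forms, and
$$
\hat\gamma^{ik}\hat\gamma^{jl}F_{ij}F_{kl}=\frac{2|\omega|^2}{V^2},\qquad
|i_XF|^2_{\hat\gamma}=\frac{|\omega|^2|X|^2-\omega(X)^2}{V}.
$$
Substitution, together with $T=2\Delta u+V^{-2}|\omega|^2$, gives (2).
The lemma is proved.

\vskip0.2cm

{\bf Remark 1}. If $\omega=\pm dV$, then $V$ is harmonic, $T=0$, and the
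Ricci tensor of $g$ is the pullback of the Ricci tensor of the base.
Over a flat base this is the Gibbons--Hawking construction \cite{GH}.
The two signs correspond to the two orientations of the Ricci-flat
model, and the formulas (2) do not distinguish them.

\vskip0.2cm

{\bf Lemma 4}. {\it Suppose that, near $q_i$, the form $\theta$ is the
standard connection of the Hopf fibration and $V=c+\frac\eps2\cot r$ for
a constant $c$. Then {\rm (1)} extends to a smooth metric at $q_i$.}

\vskip0.2cm

{\bf Proof}. Let $d\Omega^2$ be the unit metric on $S^2$, and put
$r=R^2/(2\eps)$. The Euclidean metric of $\C^2$ is
$g_E=dR^2+R^2\theta^2+\frac14R^2d\Omega^2$. The functions $a=2rV/\eps$
and $b=(\sin r/r)^2$ are smooth in $R^2$ and equal $1$ at the origin.
We have
$$
g=a\,dR^2+\frac{R^2}{a}\,\theta^2+\frac{abR^2}{4}\,d\Omega^2
=ab\,g_E+\frac{a-ab}{R^2}\,(R\,dR)^2+\frac{a^{-1}-ab}{R^2}\,(R^2\theta)^2 .
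$$
The coefficients on the right are smooth, and $R\,dR$ and $R^2\theta$
are smooth one-forms that vanish at the origin. This proves the lemma.

\vskip0.2cm

{\bf Proof of Theorem 2}. Let $\mathcal P\subset S^3$ consist of the
$2n$ points $p_i$ and $\sigma(p_i)$. For $p\in\mathcal P$ let $r_p$ be
the distance to $p$. Fix $\delta>0$ so small that the balls
$\{r_p<4\delta\}$ are disjoint and lie in the neighborhoods used in
Section 2, and put
$$
\Omega=\{x\in S^3: r_p(x)\geq\delta \mbox{ for all } p\in\mathcal P\}.
$$
By a partition of unity, choose a $\rho$-invariant connection $\theta$
that is the standard Hopf connection over every ball
$\{r_p\leq\delta\}$. In such a ball $d\theta$ is $\pm\frac12$ times the
area form of $S^2$. Therefore
$$
\omega=\pm\frac{\eps\,dr}{2\sin^2r}\qquad\mbox{for } 0<r\leq\delta.
\eqno{(3)}
$$

Next we choose $V$. Let $\zeta$ be a smooth function equal to $1$ on
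$[0,\delta/2]$ and to $0$ on $[3\delta,\infty)$, with $\zeta'<0$ in
between. Define the radial function
$$
v_0(r)=\int_r^{3\delta}\frac{\zeta(t)}{2\sin^2t}\,dt
$$
for $r\leq3\delta$, and extend it by zero. Then
$$
v_0'=-\frac{\zeta}{2\sin^2r},\qquad
\Delta v_0=-\frac{\zeta'}{2\sin^2r}\geq0, \eqno{(4)}
$$
and $\Delta v_0>0$ for $\delta\leq r\leq2\delta$. Let $w$ be a smooth
$\sigma$-invariant function on $S^3$ that vanishes on the balls
$\{r_p\leq\delta\}$ and satisfies $\Delta w=1$ outside the balls
$\{r_p<2\delta\}$. To obtain $w$, solve the Poisson equation with a
$\sigma$-invariant right-hand side of mean zero that equals $1$ on
$\Omega$, and multiply the solution by an invariant cutoff function. For
a sufficiently small fixed $\mu>0$, the function
$$
v=\sum_{p\in\mathcal P}v_0(r_p)+\mu w
$$
satisfies $\Delta v\geq c_0$ on $\Omega$ for some $c_0>0$. Put
$V=1+\eps v$. The function $v$ is bounded below, so $V>0$ for small
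$\eps$. By Lemma 4 the metric (1) is smooth on $\wM$. It is invariant
under the circle and under $\rho$. Both $v$ and $\omega/\eps$ are
independent of $\eps$, and we now let $\eps$ tend to zero.

Consider first a ball $\{0<r\leq\delta\}$. There $V^{-2}\omega$ is a
function of $r$ times $dr$, so the mixed term in (2) vanishes. By (3)
and (4) we have $|dV|=\zeta|\omega|\leq|\omega|$ and $\Delta V\geq0$.
Hence $T\geq0$, and the vertical term is nonnegative. For
$r\leq\delta/2$ we have $\omega=\pm dV$ and $T=0$, so
$\Ric(X,X)=2|X|^2$. For $\delta/2\leq r\leq\delta$ we have
$\Ric(X,X)=(2+O(\eps))|X|^2$. Thus, for small $\eps$, the Ricci
curvature is nonnegative over these balls. By continuity this includes
the fixed points.

On the compact set $\Omega$ we have $V=1+O(\eps)$ and
$T=\eps\Delta v+O(\eps^2)$. For small $\eps$ the formulas (2) give
$$
\Ric(X_0,X_0)\geq\frac{c_0\eps}{4},\qquad
|\Ric(X_0,X)|\leq C\eps|X|,\qquad \Ric(X,X)\geq|X|^2,
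$$
with $C$ independent of $\eps$. If also $C^2\eps<c_0/4$, then the Ricci
curvature is positive over $\Omega$. We fix such an $\eps$.

It remains to remove the zeros of the Ricci tensor. We do this by an
invariant conformal change, following Ehrlich \cite{Ehrlich}. For a
function $f$ on $\wM$ put $Q(f)=2\Hess_gf+(\Delta_gf)g$. Then
$$
\Ric(e^{-2tf}g)=\Ric(g)+t\,Q(f)+O(t^2).
$$
Let $K$ be the preimage of the union of the balls $\{r_p\leq\delta\}$.
The function $h=R^2$ is smooth on $K$. It has nondegenerate minima at
the fixed points and no other critical points. Thus $Q(h)>0$ near the
fixed points, and
$$
Q(e^{\lambda h})=\lambda e^{\lambda h}
\Bigl(Q(h)+\lambda\bigl(2\,dh^2+|dh|_g^2\,g\bigr)\Bigr)
$$
is positive definite on all of $K$ when $\lambda$ is large. Extend
$e^{\lambda h}$ to a smooth function $f$ on $\wM$ that is invariant
under the circle and under $\rho$. For small $t>0$ the metric
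$e^{-2tf}g$ has positive Ricci curvature on $K$, and it still has
positive Ricci curvature over $\Omega$. The theorem is proved.

\section{The smooth type and the components of the moduli space}

We use two classification results. Recall that a manifold has a
$\Pin^+$-structure exactly when $w_2=0$. The bordism group
$\Omega_4^{\Pin^+}$ is $\Z_{16}$, generated by $\R P^4$. Twisting a
$\Pin^+$-structure by the orientation double cover changes the sign of
its bordism class \cite{KT}.

Let $\mathcal N$ be the class of closed smooth non-orientable
four-manifolds with $\pi_1=\Z_2$ and $w_2=0$. A manifold
$N\in\mathcal N$ has exactly two $\Pin^+$-structures, and they differ by
this twist. So its bordism class $\kappa(N)\in\Z_{16}$, defined up to
sign, is a diffeomorphism invariant.

\vskip0.2cm

{\bf Theorem 3} \cite{Kreck99}. {\it If $N,N'\in\mathcal N$ and
$\kappa(N)=\pm\kappa(N')$, then $N\,\#\,k(S^2\times S^2)$ and
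$N'\,\#\,k'(S^2\times S^2)$ are diffeomorphic for some $k,k'\geq0$.}

\vskip0.2cm

This is Kreck's stable classification theorem for the normal $1$-type
that corresponds to tangential $\Pin^+$-structures.

\vskip0.2cm

{\bf Theorem 4} \cite{HKT}. {\it Two manifolds $N,N'\in\mathcal N$ are
homeomorphic if and only if $\chi(N)=\chi(N')$ and
$\kappa(N)\equiv\pm\kappa(N')\pmod 8$.}

\vskip0.2cm

This is the case of the classification in \cite{HKT} in which $w_2$ and
the Kirby--Siebenmann invariant vanish. The Arf invariant used there is
the reduction of $\kappa$ modulo $8$.

We shall compute $\kappa$ by counting fixed points with signs. Realize
$\Pin^+(5)$ in the Clifford algebra with $e_j^2=1$, so that $e_j$ covers
the reflection in $e_j^\perp$. The element
$\mathbf e=e_1e_2e_3e_4e_5$ is central, covers $-\mathrm{Id}$, and
satisfies $\mathbf e^2=1$.

Let $Z$ be a compact simply connected spin five-manifold. Let $I$ be an
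isometric involution of $Z$ whose fixed set is finite, non-empty and
disjoint from $\partial Z$. The $\Pin^+$-structure $P$ of $Z$ is unique,
so $dI$ has exactly two lifts $\pm\tilde I$ to $P$. At a fixed point $q$
we have $dI=-\mathrm{Id}$. Hence $\tilde I$ acts on the fibre $P_q$ as
multiplication by $\nu(q)\mathbf e$, where $\nu(q)=\pm1$. We call
$\nu(q)$ the {\it sign} of $q$. The other lift reverses all the signs.

\vskip0.2cm

{\bf Lemma 5}. {\it {\rm (a)} The manifold $\partial Z/I$ has a
$\Pin^+$-structure with bordism class $\pm\sum_q\nu(q)\in\Z_{16}$.

{\rm (b)} If $Z$ is closed and has positive scalar curvature, then
$\sum_q\nu(q)=0$ in $\Z$.}

\vskip0.2cm

{\bf Proof}. (a) The map $\tilde I^2$ covers the identity, so it is
multiplication by $1$ or by $-1$. At a fixed point it equals
$\mathbf e^2=1$. Thus $\tilde I$ is an involution. Remove small
invariant balls around the fixed points and divide by $I$. We obtain a
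$\Pin^+$-bordism between $\partial Z/I$ and a disjoint union of copies
of $\R P^4$, one for each fixed point. Near $q$ the lift is isomorphic
to the map $(x,h)\mapsto(-x,\nu(q)\mathbf eh)$ of $D^5\times\Pin^+(5)$.
So the structure on the corresponding copy of $\R P^4$ depends only on
$\nu(q)$. Changing $\nu(q)$ twists it by the covering $S^4\to\R P^4$,
and therefore changes the sign of its class. This proves (a).

(b) The map $J(x,z)=(Ix,\bar z)$ is an orientation-preserving isometric
involution of $Z\times S^1$. Its fixed points are $(q,\pm1)$. Trivialize
$TS^1$ by a parallel unit field. The spin structure of $Z$ then induces
one on $Z\times S^1$. Its points are classes $[f,z,h]$, where $f\in P$
lies over a positive frame, $z\in S^1$, and $h\in\Spin(6)$. Since $e_6$
commutes with $\Spin(5)$, the formula
$$
\tilde J[f,z,h]=[\tilde If,\bar z,e_6h],
$$
read in the associated $\Pin^+(6)$-bundle, defines a lift of $dJ$ to
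this spin structure. At both points $(q,\pm1)$ the lift acts as
$\nu(q)e_1\cdots e_6$.

By the Atiyah--Bott fixed point formula \cite{AB}, the equivariant index
of the Dirac operator at $\tilde J$ equals $2c_1\sum_q\nu(q)$. Here
$c_1$ is the supertrace of $e_1\cdots e_6$ on spinors, divided by
$\det(1-dJ)=2^6$. This supertrace has absolute value $8$, so
$c_1\neq0$. The product $Z\times S^1$ has positive scalar curvature. By
the Lichnerowicz formula it has no harmonic spinors, and the index
vanishes. The lemma is proved.

\vskip0.2cm

From now on $g$ denotes the metric on $\wM(n,s)$ given by Theorem 2. The
next lemma is a variant of the doubling construction for positive scalar
curvature.

\vskip0.2cm

{\bf Lemma 6}. {\it There is a compact simply connected spin
five-manifold $Z(n,s)$ with boundary $\wM(n,s)$ and an involution $I$
that extends $\iota$, with the following properties.

{\rm (a)} $I$ has exactly $n$ fixed points, and for one of its two lifts
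their signs are $s_1,\ldots,s_n$.

{\rm (b)} $I$ preserves a metric of positive scalar curvature that
equals the product $dy^2+g$ near the boundary.}

\vskip0.2cm

{\bf Proof}. Let $t$ be the distance to $\partial W$ in $(W,g)$. Since
$\rho$ is an isometry, $g=dt^2+g_t$ in a collar of $\partial W$, with
$g_t$ even in $t$. In particular $\Delta_gt=0$ on $\partial W$. In the
collar,
$$
\partial_t(\Delta_gt)=-|\Hess_gt|^2-\Ric(\partial_t,\partial_t)\leq0,
$$
so $\Delta_gt\leq0$ there. Choose a smooth concave nondecreasing
function $\phi(t)$ that equals $t$ near zero and becomes constant inside
the collar. Then $\Delta_g\phi=\phi''+\phi'\Delta_gt\leq0$ on $W$.

Let $Z$ be obtained from $W\times[0,\pi]$ by collapsing
$\{x\}\times[0,\pi]$ to a point for each $x\in\partial W$. Give it the
metric
$$
G=g+\phi^2d\psi^2,\qquad 0\leq\psi\leq\pi .
$$
Near $\partial W$, the pair $(t,\psi)$ forms polar coordinates on a flat
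half-disk. The metric $G$ is smooth there because $g_t$ is even. Its
scalar curvature satisfies
$$
\scal_G=\scal_g-2\,\frac{\Delta_g\phi}{\phi}\geq\scal_g>0 .
$$
The boundary of $Z$ is formed by the two copies $\psi=0$ and $\psi=\pi$
of $W$, and we identify it with $(\wM,g)$. It is totally geodesic, since
it is the fixed set of $\psi\mapsto-\psi$ in the metric given by the
same formula for $\psi\in\R/2\pi\Z$. The manifold $Z$ is diffeomorphic
to $W\times[0,1]$ with rounded corners. By Lemma 1 it is simply
connected and spin.

The map $I(x,\psi)=(-x,\pi-\psi)$ is an isometry that extends $\iota$.
Its fixed points are $(q_i,\pi/2)$. To find their signs, write $I$ as
the composition of the reflection $\psi\mapsto\pi-\psi$ with the action
of $-1\in S^1$.

The reflection fixes the connected hypersurface $W\times\{\pi/2\}$.
Along this hypersurface, use frames that consist of a positive frame of
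$W$ followed by a fixed choice of unit normal. Over these frames a lift
of the reflection acts as $\pm e_5$. The sign is constant by
connectedness, and we choose the lift for which it is positive.

Now lift the path $e^{i\tau}$, $0\leq\tau\leq\pi$, of isometries to $P$,
starting at the identity. At $(q_i,\pi/2)$ the weights are $(1,s_i)$.
So, up to replacing $\tau$ by $-\tau$, the lift acts there as
$$
\Bigl(\cos\frac\tau2+\sin\frac\tau2\;e_1e_2\Bigr)
\Bigl(\cos\frac\tau2+s_i\sin\frac\tau2\;e_3e_4\Bigr).
$$
At $\tau=\pm\pi$ this equals $s_ie_1e_2e_3e_4$. The composite lift of
$I$ therefore acts as $s_i\mathbf e$, which proves (a).

It remains to make the metric a product near $\partial Z$. In normal
coordinates $G=dy^2+g+D_y$. Since the boundary is totally geodesic,
$D_y=O(y^2)$ and $\partial_yD_y=O(y)$, and the same bounds hold for
tangential derivatives. For small $\eta>0$ take a logarithmic cutoff
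$\beta(y)\in[0,1]$ that vanishes near $0$, equals $1$ for $y\geq\eta$,
and satisfies $|y\beta'|+|y^2\beta''|\leq\eta$. The metric
$dy^2+g+\beta D_y$ is invariant under $I$. On $\{y\leq\eta\}$ its
$1$-jet differs from that of $dy^2+g$ by $O(\eta)$, and
$\partial_y^2(\beta D_y)=\beta\,\partial_y^2D_y+O(\eta)$. Scalar
curvature is affine in the second derivatives of the metric. Hence the
new scalar curvature is
$$
(1-\beta)\scal_g+\beta\scal_G+O(\eta),
$$
which is positive for small $\eta$. The lemma is proved.

\vskip0.2cm

{\bf Proof of Theorem 1}. The metrics $g(n,s)$ were constructed in
Theorem 2. Lemmas 1, 5(a) and 6(a) show that $M(n,s)\in\mathcal N$ and
$$
\chi(M(n,s))=n,\qquad \kappa(M(n,s))=\pm s\in\Z_{16}. \eqno{(5)}
$$
This gives (b), and together with Theorem 4 it gives (a).

For (c), we may assume that the path of metrics is smooth and constant
near its ends. Lift it to an $\iota$-invariant path $g_a$,
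$0\leq a\leq1$, on $\wM(n,s)$. For large $L$ the metric $dy^2+g_{y/L}$
on $\wM(n,s)\times[0,L]$ has positive scalar curvature, because it
differs from the product metrics by terms whose contribution to the
curvature is $O(1/L)$. Attach $Z(n,s)$ to one end of this cylinder.
Attach $Z(n,s')$ to the other end by a lift of $\Phi$, which intertwines
the deck involutions.

By Lemma 6(b) we obtain a closed five-manifold of positive scalar
curvature with an isometric involution. It is simply connected and spin,
since it is glued from simply connected spin pieces along simply
connected boundaries. The involution is free on the cylinder. A lift of
it restricts to one of the two lifts on each of $Z(n,s)$ and $Z(n,s')$.
So the sum of the signs of its fixed points is $\pm s\pm s'$. By Lemma
5(b) this sum is zero, and $|s|=|s'|$. Theorem 1 is proved.

\vskip0.2cm

{\bf Proof of the theorem of the introduction}. (1) For odd $n\geq5$
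take $M(n,5)$ and $M(n,3)$. For even $n\geq6$ take $M(n,6)$ and
$M(n,2)$. In both cases $s\equiv-s'\pmod8$ and
$s\not\equiv\pm s'\pmod{16}$. By Theorem 1 the two manifolds are
homeomorphic, are not diffeomorphic, and have positive Ricci curvature.
By Example 0 and Lemma 2,
$$
\R P^4\,\#\,k(S^2\times S^2)\cong M(2k+1,1).
$$
For $k\geq3$ this manifold forms such a pair with $M(2k+1,7)$.

(2) Choose $m\in\{1,\ldots,16\}$ that represents $\kappa(N)$, and put
$m_j=m+16j$ for $j=0,\ldots,\ell-1$. By (5) and Theorem 3, $N$ and
$M(m_j,m_j)$ become diffeomorphic after adding copies of
$S^2\times S^2$ to both. By Lemma 2 and comparison of Euler
characteristics, for all sufficiently large $k$ there are
diffeomorphisms
$$
N\,\#\,k(S^2\times S^2)\cong M(n,m_j),\qquad n=\chi(N)+2k,\quad
j=0,\ldots,\ell-1 .
$$
Pull the metrics $g(n,m_j)$ back to $N\,\#\,k(S^2\times S^2)$.

The Ricci-positive metrics form an open subset of the space of symmetric
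tensors with the $C^\infty$ topology, so the path components of this
subset are open. The union of all translates of one path component under
diffeomorphisms is therefore open and closed, and so is its image in the
moduli space. The numbers $m_j$ are positive and distinct. By Theorem
1(c), our $\ell$ metrics lie in different unions of this kind. Hence
they lie in different components of the moduli space. The proof is
complete.

\vskip0.2cm

{\bf Remark 2}. By Lemma 2, the two members of each pair in part (1)
have the same universal cover. For example, the connected sum of four
copies of $S^2\times S^2$ has two free involutions that are conjugate by
a homeomorphism but by no diffeomorphism, and each of them preserves a
metric of positive Ricci curvature.

\end{document}
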